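\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rmk}[prop]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\title[The focus-focus locus of a Monge--Amp\`ere metric]{The focus-focus locus of a real Monge--Amp\`ere metric is analytic but need not be straight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

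\begin{abstract}
The singular set of the real Monge--Amp\`ere metrics that arise in Mirror Symmetry is a free boundary of codimension two. We prove, in all dimensions and without any symmetry, that its focus-focus part is real analytic whenever the potential is strictly convex and $C^1$ up to the singular set. Along it, the potential is an Ooguri--Vafa term plus a remainder of class $C^{2,\alpha}$ in the normal variables, and both depend analytically on the tangential variables. It follows that optimal transport between convex polytopes has analytic free boundaries in the facets. We also show that for Calabi--Yau hypersurfaces in $(\mathbb P^1)^{d+1}$, $d\ge3$, with suitable polarizations, the singular set is not piecewise linear.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Gross--Wilson~\cite{GW00} and Kontsevich--Soibelman~\cite{KS06} conjectured that maximally degenerating Calabi--Yau metrics collapse to a real Monge--Amp\`ere metric on an affine manifold with singularities in codimension two. The generic region of such a degeneration is now understood, thanks to Li and Blum--Liu~\cite{Li23,Li26,BL26}. The singular set cannot be avoided, since without it the only compact examples are quotients of tori~\cite{CY82}.

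On the boundary of a simplex, the equation was solved in~\cite{HJMM24}. Andreasson, Hultgren, Jonsson, Mazzon and McCleerey~\cite{AHJMM} then proved that the solution is strictly convex and $C^{1,\alpha}$ up to the singular set. In that example the singular set is fixed by symmetry. In general its position is one of the unknowns: it is a \emph{free boundary}, as Andreasson and Hultgren explain in~\cite{AH23}. This raises two questions. How regular is the free boundary? Is it piecewise linear, as it is in the symmetric examples and in combinatorial models such as~\cite{HZ02}? The affine structure alone answers neither, since the local model in~\cite{KS06} allows the graph of an arbitrary continuous function.

We write that local model as a transmission problem. Fix $d\ge3$ and $\kappa\ne0$. Use coordinates $(a,b,s)\in\R\times\R\times\R^{d-2}$, and let $N$ be an open ball centered on the \emph{wall} $\{a=0\}$. Consider continuous functions $\phi\colon N\to\R$ such that
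\begin{equation}\tag{$\star$}
\det D^2\phi=1\ \text{ on }\{a\ne0\},
\qquad
\phi_a(0+,\cdot)-\phi_a(0-,\cdot)=\kappa\max(\phi_b,0)\ \text{ on }\{a=0\},
\end{equation}
and set
\[
\Sigma=\{a=0,\ \phi_b=0\}.
\]
The second condition says that $\phi$ is $C^1$ across the wall in the chart $(a,b,s)$ where $\phi_b<0$, and in the chart $(a,b+\kappa a^+,s)$ where $\phi_b>0$. These two charts define a special affine structure on $N\setminus\Sigma$ with \emph{focus-focus} monodromy $b\mapsto b\pm\kappa a$, and $g=D^2\phi$ is a Monge--Amp\`ere metric for this structure.

\begin{thmA}
Let $\phi$ be a solution of~$(\star)$ that is $C^1$ and strictly convex on each of the sets $N\cap\{\pm a\ge0\}$, and suppose $\Sigma\ne\emptyset$. Then $\kappa>0$, the set $\Sigma$ is a real analytic submanifold of codimension two, and $D\phi|_\Sigma$ is a real analytic embedding.

Moreover, put $\beta=\phi_b$. Near any point of $\Sigma$ we have
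\begin{equation}\label{equ:expansion}
\phi-b\beta=-\frac{\kappa}{4\pi\mu(s)}\operatorname{Re}(\zeta^2\log\zeta)+w(a,\beta,s),
\qquad \zeta=a+i\mu(s)\beta,
\end{equation}
with $-3\pi/2<\arg\zeta\le\pi/2$. Here $\mu>0$ is real analytic, and $s\mapsto w(\cdot,\cdot,s)$ is real analytic with values in $C^{2,1/8}$ of a disc.
\end{thmA}

In the coordinates $(a,\beta,s)$, the metric therefore has the Ooguri--Vafa form
\[
g=\frac{\kappa}{2\pi\mu}\log\frac1{|\zeta|}\,(da^2+\mu^2d\beta^2)+O(1).
\]
In dimension two, $\Sigma$ is a point and holomorphic methods apply; the singularities on the boundary of the $3$-simplex were analyzed in~\cite{JMPS23}. In higher dimensions, the usual model is the product of a two-dimensional solution with a flat factor, see~\cite{LYZ05}. Theorem~A describes the general solution, for which both the position of $\Sigma$ and the modulus $\mu$ vary with $s$.

We give two global applications. By a \emph{ridge} of a polytope we mean a face of codimension two. The second application takes place in the setting of~\cite{AH23}, which we recall in Section~\ref{sec:polytopes}. There $A$ is the boundary of a reflexive polytope, $B$ is the boundary of the dual polytope defined by a height function, and the singular set is the intersection of the ridges of $B$ with the preimage of the ridges of $A$ under the c-gradient.

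\begin{thmB}
\hfill
\begin{itemize}
\item[(i)] Let $T$ be the optimal transport map between the uniform measures on two convex polytopes $P,Q$ of dimension $d$. Let $F$ be an open facet of $P$ and $G$ an open ridge of $Q$. Then $F\cap T^{-1}(G)$ is a real analytic hypersurface of $F$, possibly empty, and $T$ maps it onto an open subset of $G$ by a real analytic diffeomorphism.
\item[(ii)] Let $\Psi$ solve the real Monge--Amp\`ere equation on $B$ for Lebesgue measure, and assume that its c-gradient $T\colon B\to A$ is a homeomorphism. Suppose that $x$ lies in an open ridge of $B$, and that $T(x)$ lies in an open ridge of $A$ whose closure contains the primitive normals of the two facets through $x$. Then near $x$ the singular set is a real analytic submanifold of codimension two, and $T$ restricts to a real analytic embedding of it.
\end{itemize}
In both cases the expansion~\eqref{equ:expansion} holds in suitable coordinates.
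\end{thmB}

In~(i), Collins and Tong~\cite{CT25} proved that the potential is $C^{1,1-\epsilon}$, and Collins, Firester and Tong~\cite{CFT26} showed that it is not $C^{1,1}$ at the points in question. We know of no earlier regularity result for the free boundary when $d\ge3$. By~\cite[Theorem~B]{AHJMM} and its proof, (ii) applies at every point of the open codimension two strata on the boundary of a simplex. Thus the H\"older homeomorphisms between these strata found there are real analytic.

Our last result answers the second question in the negative. Fix $l_0,\dots,l_d>0$, and let
\[
B=\Big\{x\in\R^{d+1}:\sum|x_i|=1\Big\},\qquad P=B\cap\R^{d+1}_{\ge0}.
\]
Let $Q$ be the image of the box $\prod[0,l_i]$ in $\R^{d+1}/\R(1,\dots,1)$. Let $\phi$ be the potential of the optimal transport map from $P$ to $Q$, extended evenly to $B$. When the $l_i$ are integers, $B$ is the essential skeleton of the standard degeneration of Calabi--Yau hypersurfaces in $(\mathbb P^1)^{d+1}$, and $\phi$ is the limiting potential for the polarization $\mathcal O(2l_0,\dots,2l_d)$; see Remark~\ref{rmk:NA}.

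\begin{thmC}
The function $\phi$ defines a real analytic Monge--Amp\`ere metric outside a finite cell complex $\Sigma\subset B$ of dimension $d-2$. The set $\Sigma$ consists exactly of the points near which the Hessian of $\phi$ on the open facets is unbounded. Its open $(d-2)$-cells are real analytic.

If $l_1\ne l_2$, and $l_0$ is sufficiently large in terms of $l_1,\dots,l_d$, then one of these cells has no nonempty open subset contained in an affine subspace of dimension $d-2$. In particular, $\Sigma$ is not piecewise linear.
\end{thmC}

For $d=3$, the singular set is thus a finite graph with real analytic open edges, some of which contain no line segment. We understand the discussion of the local model in~\cite{KS06} as suggesting that the edges should be straight in the metric picture.

Two limitations should be stated. We do not treat strata of codimension three or more, such as the vertices when $d=3$. Also, strict convexity and $C^1$ regularity are hypotheses in Theorems~A and~B(ii). Theorems~B(i) and~C are unconditional, because Caffarelli's boundary regularity~\cite{Caf92} supplies these properties, as it does in~\cite{AHJMM}.

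\medskip
To prove Theorem~A, we straighten $\Sigma$ by a partial Legendre transform. This device goes back to Kinderlehrer and Nirenberg~\cite{KN77}, and was used in codimension two for the thin obstacle problem in~\cite{KPS15,KRS17}. It leads to Zharkov's split Monge--Amp\`ere equation~\cite{Zha04}, which is not uniformly elliptic near $\Sigma$. We bound the tangential second derivatives using a Jacobi inequality, in the spirit of~\cite{Yuan23}, and an explicit harmonic barrier. These bounds make the gradient quasiconformal on each normal slice, which gives enough compactness to show that all blow-ups are quadratic. Analyticity then follows from the parameter trick of~\cite{Ang90}, also used in~\cite{KRS17}, once the singular coefficient has been eliminated by solving the equation on the slices.

\medskip
The paper is organized as follows. Section~\ref{sec:setup} introduces the mixed coordinates. The tangential estimates are proved in Section~\ref{sec:tangential}, and blow-ups are studied in Section~\ref{sec:blowup}. Theorems~A, B and~C are proved in Sections~\ref{sec:analytic}, \ref{sec:polytopes} and~\ref{sec:curved}.

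\section{Setup}\label{sec:setup}
We use three groups of standard facts.
\begin{itemize}
\item[(F1)] Strictly convex Alexandrov solutions of $\det D^2\phi=1$ are real analytic. If smooth convex solutions converge locally uniformly to a strictly convex function, they converge smoothly. Entire convex solutions are quadratic polynomials. See~\cite{Fig17}.
\item[(F2)] Planar quasiconformal embeddings with a common dilatation bound are uniformly locally quasisymmetric, and uniformly quasisymmetric if they are defined on $\R^2$. A locally bounded sequence of them has a locally uniformly convergent subsequence, whose limit is constant or a quasiconformal embedding with the same bound. See~\cite{AIM09}.
\item[(F3)] The optimal transport map between the uniform measures on two convex bodies is a homeomorphism of the closed bodies. It is the gradient of a function that is $C^1$ and strictly convex up to the boundary, with constant Hessian determinant. See~\cite{Caf92} and~\cite[Theorem~1.1]{AHJMM}.
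\end{itemize}

Until the end of Section~\ref{sec:analytic}, $\phi$ is as in Theorem~A. We work near a point of $\Sigma$, which we take to be the origin. The one-sided gradients agree there. After subtracting an affine function of $(a,s)$, we have $\phi(0)=0$ and $D\phi(0)=0$, so $\phi>0$ elsewhere.

Near a point of the wall outside $\Sigma$, the function $\phi$ is $C^1$ and strictly convex in the appropriate chart. Its tangential gradient on the wall is injective, so the gradient image of the wall has measure zero. Thus $\phi$ is an Alexandrov solution, and it is real analytic on $N\setminus\Sigma$ by~(F1).

Write $(\alpha,\beta,\sigma)=(\phi_a,\phi_b,D_s\phi)$. The Laplacian of $g$ is $\Delta_g=\phi^{ij}\partial_i\partial_j$, because the cofactor matrix of a Hessian is divergence free. In every affine chart, the coordinates $x_i$ and the functions $\phi_j$ are harmonic, and $g(\nabla x_i,\nabla\phi_j)=\delta_{ij}$. The change of charts replaces $(b,\alpha)$ by $(b+\kappa a,\alpha-\kappa\beta)$ on $\{a>0\}$. Hence $a,\beta,s,\sigma$ are single-valued harmonic functions on $N\setminus\Sigma$. The function $\Pi:=a\alpha+b\beta$ is also single-valued, and
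\begin{equation}\label{equ:laplacians}
\Delta_g\phi=d,\qquad \Delta_g\Pi=4.
\end{equation}

Put $z=(a,\beta)$. By strict convexity, $(a,b,s)\mapsto(z,s)$ is a homeomorphism onto an open set. It takes $\Sigma$ to the \emph{axis} $\{z=0\}$, and is an analytic diffeomorphism elsewhere. We work on a relatively compact cylinder $Z=\{|z|<\rho_0,\ |s|<r_0\}$, which we shrink as needed. A star, as in $Z^*$, indicates that the axis has been removed. Note that $\Pi=O(|z|)$.

Regard $K=\phi-b\beta$ as a function of $(z,s)$. On each closed half of $Z$ it is $C^1$, with
\[
dK=\alpha\,da-b\,d\beta+\sigma\cdot ds.
\]
It is analytic outside $\{a=0,\ \beta\ge0\}$, and $K-\kappa a^+\beta$ is analytic near $\{a=0,\ \beta>0\}$. So
\[
V=-K_{\beta\beta}=\frac1{\phi_{bb}},\qquad H=D^2_sK=D_s\sigma,\qquad
W=D^2_{(a,s)}K=\begin{pmatrix}K_{aa}&\sigma_a^{\,t}\\ \sigma_a&H\end{pmatrix}
\]
are analytic on $Z^*$. We have $g=W+V\,d\beta^2$, and the equation becomes $\det W=V$. Equivalently,
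\begin{equation}\label{equ:slice}
K_{\beta\beta}+qK_{aa}=h,\qquad\text{where}\quad q=\det H,\quad h=\sigma_a\cdot\adj(H)\sigma_a.
\end{equation}
The volume form of $g$ is $V\,dz\,ds$. Since the coordinates $(z,s)$ are harmonic,
\begin{equation}\label{equ:L}
L:=V\Delta_g=\adj(W):D^2_{(a,s)}+\partial_\beta^2 .
\end{equation}
On functions of $z$ alone, $L$ acts as $q\partial_a^2+\partial_\beta^2$.

The axis is invisible to the maximum principle.
\begin{lem}\label{lem:max}
Let $U\Subset Z$ be open. Let $u\in C^2(U^*)$ be bounded above, with $Lu\ge0$, and suppose that $\limsup u\le0$ at every point of $\partial U$ off the axis. Then $u\le0$.
\end{lem}
\begin{proof}
For $z\ne0$, the map $s\mapsto\sigma(z,s)$ is injective and uniformly bounded, with Jacobian $q$. Hence $\int q\,ds\le C$. So if $\chi$ is a function of $z$, then
\[
\int_{Z^*}|\nabla\chi|_g^2\,d\!\vol_g=\int_{Z^*}(q\chi_a^2+\chi_\beta^2)\,dz\,ds\le C\int|D\chi|^2dz.
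\]
The right side can be made arbitrarily small with $\chi=0$ near $0$ and $\chi=1$ outside an arbitrarily small disc. For $\epsilon>0$, extend $u_\epsilon=(u-\epsilon)^+$ by zero to $Z^*$. Testing $\Delta_gu\ge0$ against $\chi^2u_\epsilon$ gives $\int\chi^2|\nabla u_\epsilon|^2\le4\int u_\epsilon^2|\nabla\chi|^2$. Therefore $u_\epsilon$ is constant on $Z^*$, and so it vanishes.
\end{proof}

\section{Tangential estimates}\label{sec:tangential}
Set $\delta=1/(d-1)$.
\begin{lem}\label{lem:jacobi}
If $\ell$ is one of the functions $a,\beta,s_i,\sigma_i$, then $|\nabla\ell|_g^{-2\delta}$ is superharmonic on $Z^*$.
\end{lem}
\begin{proof}
First let $\ell=\partial_e\phi$, with $e=\partial_b$ or $e=\partial_{s_i}$. Then $|\nabla\ell|^2=\phi_{ee}$. At a given point, choose unimodular affine coordinates in which $\phi_{ij}=\delta_{ij}$ and $e$ is a multiple of $\partial_1$. Differentiating the equation gives $\sum_i\phi_{1ii}=0$ and $\Delta_g\phi_{11}=\sum_{i,j}\phi_{1ij}^2$. Hence
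\begin{equation}\label{equ:jacobi}
\Delta_g\log\phi_{ee}=\sum_{i>1}\phi_{11i}^2+\sum_{i,j>1}\phi_{1ij}^2
\ \ge\ \delta\sum_i\phi_{11i}^2=\delta\,|\nabla\log\phi_{ee}|^2 ,
\end{equation}
which is the assertion. The local Legendre transform of $\phi$ solves the same equation and defines the same metric. Applying~\eqref{equ:jacobi} to it gives the cases $\ell=a$ and $\ell=s_i$.
\end{proof}

\begin{prop}\label{prop:bounds}
After shrinking $Z$, there is a constant $C$ such that on $Z^*$ we have $V\ge C^{-1}$ and
\begin{equation}\label{equ:bounds}
C^{-1}(V\,da^2+|ds|^2)\le W\le C(V\,da^2+|ds|^2),\qquad |D_z\sigma|^2\le CV .
\end{equation}
\end{prop}
\begin{proof}
Fix $r<r_0$, and let $2c>0$ be the minimum of $\phi$ on $\{z=0,\ |s|=r\}$. By~\eqref{equ:laplacians}, the continuous function
\[
\xi=c-\phi+\tfrac d4\Pi
\]
is harmonic on $Z^*$. It is positive at the origin. For small $\eta$, it is negative on $\{|z|\le\eta,\ |s|=r\}$. Let $u$ be one of the positive superharmonic functions of Lemma~\ref{lem:jacobi}. For small $\epsilon>0$ we have $u\ge\epsilon\xi$ on the compact set $\{|z|=\eta,\ |s|\le r\}$. By Lemma~\ref{lem:max}, the same holds in the tube $\{|z|<\eta,\ |s|<r\}$. Thus the gradients of $a,\beta,s_i,\sigma_i$ are bounded near the origin.

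These gradients are given by
\[
|\nabla\beta|^2=\frac1V,\qquad
|\nabla\sigma_i|^2=H_{ii}+\frac{(\partial_\beta\sigma_i)^2}V,\qquad
|\nabla s_i|^2=(H^{-1})_{ii}+\frac qV(H^{-1}\sigma_a)_i^2 .
\]
So $V\ge C^{-1}$, $C^{-1}\le H\le C$ and $|D_z\sigma|^2\le CV$. By~\eqref{equ:slice}, also $K_{aa}\le CV$. This gives the upper bound for $W$, and the lower bound follows from $\det W=V$.
\end{proof}

By~\eqref{equ:bounds}, $\Delta_g|s|^2$ is bounded. Hence there is a constant $C_1$, depending only on the constant in~\eqref{equ:bounds} and on $d$, such that
\begin{equation}\label{equ:barrier}
|s-s_1|^2-C_1\Pi\quad\text{is superharmonic for every }s_1\in\R^{d-2}.
\end{equation}

\section{Blow-ups}\label{sec:blowup}
We first remove the kink of $K$. Let $\Theta(z)=\chi_0(z/|z|)\,a^+\beta$, where $\chi_0$ is a smooth function on the circle, supported near $(0,1)$ and equal to $1$ near that point. Put
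\[
K^\circ=K-\kappa\Theta+C_0(a^2-\beta^2).
\]
This function is $C^1$ on $Z$ and smooth on $Z^*$. Choose $C_0$ so large that $K^\circ_{aa}\ge K_{aa}$ and $-K^\circ_{\beta\beta}\ge V$. Then $K^\circ$ is convex in $(a,s)$ and concave in $\beta$. By Proposition~\ref{prop:bounds}, both $K^\circ_{aa}$ and $-K^\circ_{\beta\beta}$ are comparable to $V$.

On each slice $\{s=\text{const}\}$, consider the map
\[
F=(K^\circ_a,-K^\circ_\beta),\qquad
DF=\begin{pmatrix}K^\circ_{aa}&K^\circ_{a\beta}\\-K^\circ_{a\beta}&-K^\circ_{\beta\beta}\end{pmatrix}.
\]
It is strictly monotone, hence injective, and $|DF|^2\le C\det DF$. So $F$ is a quasiconformal embedding, with a uniform bound on its dilatation. The same bound holds for the map
\[
F^t=F+t(\beta,-a),\qquad t\in\R,
\]
which corresponds to $K^\circ+ta\beta$.

Define
\[
v(s,\rho)=\frac{K^\circ_\beta(0,-\rho,s)-K^\circ_\beta(0,\rho,s)}{2\rho}.
\]
This is an average of $-K^\circ_{\beta\beta}$, so $v\ge C^{-1}$. Also $\rho^2v\to0$ as $\rho\to0$.

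Consider points $(0,s_j)$ in a compact subset of $Z$ and radii $\rho_j\to0$. Put $v_j=v(s_j,\rho_j)$ and
\begin{equation}\label{equ:rescale}
K_j(z,s)=\frac{K(\rho_jz,\ s_j+\rho_j\sqrt{v_j}\,s)}{\rho_j^2v_j}+P_j(z,s),
\end{equation}
where $P_j$ is the sum of an affine function and a multiple of $a\beta$. Define $K_j^\circ$ from $K^\circ$ by the same formula. Quantities attached to $K_j$ or $K_j^\circ$ carry the index $j$. We choose $P_j$ so that $K_j^\circ$ and its gradient vanish at the origin, and so that on the slice $s=0$,
\begin{equation}\label{equ:normal}
F_j(0,1)-F_j(0,-1)=(0,2).
\end{equation}
The domains of the $K_j$ exhaust $\R^d$. Each $K_j$ satisfies $\det W_j=V_j$, with kink $\kappa/v_j$. The estimates~\eqref{equ:bounds} and~\eqref{equ:barrier} hold with the same constants, where $\Pi_j=a\partial_aK_j-\beta\partial_\beta K_j$.

\begin{lem}\label{lem:compact}
The $K_j$ are locally uniformly Lipschitz. A subsequence converges locally uniformly on $\R^d$ to a function $K_\infty$. Off the axis, the convergence is smooth in the charts, and $V_\infty>0$. If $v_j\to\infty$, then $K_\infty$ is a quadratic polynomial with $V_\infty=1$.
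\end{lem}
\begin{proof}
\textbf{Step 1}: compactness.

By~\eqref{equ:normal} and~(F2), the maps $F_j$ on the slice $s=0$ are locally bounded. Since $V_j^2\le C\det DF_j$, the functions $V_j(\cdot,0)$ are locally bounded in $L^2$. By~\eqref{equ:bounds}, $D_z\sigma_j(\cdot,0)$ is locally bounded in $L^4$. Morrey's inequality shows that $\sigma_j(\cdot,0)$ is locally bounded. As $H_j$ is bounded, the $K_j^\circ$ are locally bounded on $\R^d$. Being convex in $(a,s)$ and concave in $\beta$, they are locally uniformly Lipschitz, and hence so are the $K_j$.

Pass to a subsequence along which $K_j^\circ$ and $K_j$ converge and $v_j\to v_\infty\in(0,\infty]$. By~(F2), the maps $F_j$ converge locally uniformly on each slice, to a map $F_\infty$. In particular, $K_\infty$ is $C^1$ as a function of $\beta$.

\smallskip
\textbf{Step 2}: in each chart, $K_\infty$ is strictly convex in $(a,s)$ and strictly concave in $\beta$.

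If $v_\infty<\infty$, this follows from~\eqref{equ:bounds} and $V_j\ge(Cv_j)^{-1}$. Suppose that $v_\infty=\infty$, so that $K_\infty=\lim K_j^\circ$. For $R>1$, set
\[
G_R(s)=2K_\infty(0,0,s)-K_\infty(0,R,s)-K_\infty(0,-R,s).
\]
This function is nonnegative on $\R^{d-2}$, and its Hessian is bounded independently of $R$. So $\sqrt{G_R}$ is Lipschitz, uniformly in $R$. By~\eqref{equ:normal}, $G_R(0)\ge2(R-1)$. For each $s$, we therefore have $G_R(s)>0$ when $R$ is large. It follows that no map $F^t_\infty$ is constant on any slice. By~(F2), all these maps are quasiconformal embeddings.

Suppose that $K_\infty$ is affine on a segment parallel to the $\beta$-axis. Then the second component of every $F_\infty^t$ takes equal values at the endpoints. For a suitable $t$, so does the first component, which contradicts injectivity. The same argument excludes segments parallel to the $a$-axis. Since $W_j\ge C^{-1}|ds|^2$, the claim follows.

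We also record that $b=-\partial_\beta K_\infty$ tends to $\pm\infty$ as $\beta\to\pm\infty$ in this case. Indeed, fix $(a,s)$ and $R>1$. Choose $t$ so that the first component of $F^t_\infty$ takes the same value at $(a,0)$ and $(a,R)$. Quasisymmetry gives $b(a,R)-b(a,0)\ge c(R)\big(b(a,1)-b(a,0)\big)$, where $c(R)\to\infty$. Negative $\beta$ is treated in the same way.

\smallskip
\textbf{Step 3}: conclusion.

Near a point off the axis, invert the partial Legendre transform in a chart by setting $\phi_j=\max_\beta(K_j+b\beta)$. Strict concavity of $K_\infty$ keeps the maximum in the interior of the chart. So the $\phi_j$ are smooth solutions of $\det D^2\phi_j=1$ on a fixed open set, and they converge to $\phi_\infty=\max_\beta(K_\infty+b\beta)$.

The function $\phi_\infty$ is strictly convex. Indeed, suppose that it is affine on a segment, and let $\beta_0$ be the maximizer at the midpoint. The convex function $K_\infty(a,\beta_0,s)+b\beta_0$ lies below $\phi_\infty$ and touches it at the midpoint, so the two agree on the segment. By Step~2, $(a,s)$ is constant on the segment. Then so is $b=-\partial_\beta K_\infty(a,\beta_0,s)$. Now~(F1) gives smooth convergence.

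If $v_\infty=\infty$, then by Step~2, $\phi_\infty$ is finite and strictly convex on all of $\R^d$. It solves the equation outside the set corresponding to the axis. That set lies in $\{a=0\}$, and its subgradient image lies in $\{\beta=0\}$, so both have measure zero. Thus $\phi_\infty$ is an entire Alexandrov solution, and it is quadratic by~(F1). Finally, $V_\infty=1$ by~\eqref{equ:normal}.
\end{proof}

\begin{prop}\label{prop:flat}
The function $V$ tends to infinity at every point of the axis in $Z$.
\end{prop}
\begin{proof}
Suppose that $M:=\liminf V$ is finite at $(0,s_0)$. Apply Lemma~\ref{lem:compact} with $s_j=s_0$ and any $\rho_j\to0$. Choose $\eta>0$ so that $C_1|\Pi_j|\le1/2$ on $\{|z|\le\eta,\ |s|\le1\}$ for all large $j$. Put $\Gamma=\{|z|=\eta,\ |s|\le1\}$. The function $\frac12-|s|^2+C_1\Pi_j$ is subharmonic, is at most $1$ on the tube, and is nonpositive on its ends. By Lemma~\ref{lem:max}, every nonnegative superharmonic function $u$ on the punctured closed tube satisfies
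\begin{equation}\label{equ:harnack}
\min_\Gamma u\le2\liminf_{x\to0}u(x).
\end{equation}

By Lemma~\ref{lem:jacobi}, we may take $u=(v_jV_j)^\delta$. This gives $v_j\min_\Gamma V_j\le2^{1/\delta}M$. Since $V_\infty>0$, we get $v_\infty<\infty$. By the definition of $M$, we have $v_\infty V_\infty\ge M$ everywhere off the axis.

Next take $u=(v_jV_j)^\delta-M^\delta+\epsilon$, which is nonnegative for large $j$. Letting $j\to\infty$ and then $\epsilon\to0$ in~\eqref{equ:harnack}, we find that $v_\infty V_\infty=M$ somewhere on $\Gamma$. By the strong minimum principle, $V_\infty$ is constant.

By~\eqref{equ:jacobi} with $e=\partial_b$, all third derivatives $\partial_b\partial_i\partial_k\phi_\infty$ then vanish. So $\partial_a\partial_\beta K_\infty=V_\infty\,\partial_a\partial_b\phi_\infty$ is constant on the connected complement of $\{a=0,\ \beta\ge0\}$. But it jumps by $\kappa/v_\infty\ne0$ across $\{a=0,\ \beta>0\}$. This is a contradiction.
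\end{proof}

Thus $v_j\to\infty$ for every sequence in~\eqref{equ:rescale}, and every blow-up is quadratic. We draw two consequences. First,
\begin{equation}\label{equ:slow}
v(s,\tau\rho)/v(s,\rho)\to1\quad\text{as }\rho\to0,
\end{equation}
locally uniformly in $s$ and in $\tau>0$. Second, the rescaled operators $L_j$, which correspond to $\rho_j^2L$, subconverge smoothly off the axis to operators with constant coefficients. By~\eqref{equ:bounds}, the ellipticity constants of the limits are uniformly controlled.

We now prove a linear estimate by Caffarelli's compactness method~\cite{CC95}. Write
\[
Z(s_0,\rho)=\{|z|<\rho,\ |s-s_0|<\rho\,v(s_0,\rho)^{1/2}\}.
\]
\begin{prop}\label{prop:linear}
Let $0<\theta<1$ and $r<r_0$. There are $C,\rho_1>0$ with the following property. Suppose that $u\in C^2(Z^*)$ satisfies $|u|\le1$ and $|Lu|\le|z|^{-\theta}$. Then for each $|s_0|\le r$, there is an affine function $\ell(z,s)$, with coefficients bounded by $C$, such that
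\[
|u-\ell|\le C\rho^{2-\theta}\quad\text{on }Z(s_0,\rho)^*\text{ for all }\rho\le\rho_1 .
\]
\end{prop}
\begin{proof}
We claim that there are $\tau,\epsilon,\rho_1>0$ for which the following holds. Let $\rho\le\rho_1$, and rescale $Z(s_0,\rho)$ to the unit cylinder, with operator $\tilde L$. If $|u|\le1$ and $|\tilde Lu|\le\epsilon|z|^{-\theta}$ there, then there is an affine $\ell$ with bounded coefficients such that $|u-\ell|\le\tau^{2-\theta}$ on $\{0<|z|<\tau,\ |s|<2\tau\}$.

Since $L$ annihilates affine functions, the claim can be iterated at the radii $\rho_k=\tau^k\rho_1$, starting from a small multiple of $u$. The $k$th affine correction has $z$-gradient $O(\rho_k^{1-\theta})$ and $s$-gradient $O(\rho_k^{1-\theta}v(s_0,\rho_k)^{-1/2})$. By~\eqref{equ:slow}, both bounds decrease geometrically. Summing the corrections proves the proposition.

To prove the claim, take a sequence $u_j$ as above with $\rho_j\to0$ and $\epsilon_j\to0$. A subsequence converges locally uniformly off the axis to a bounded solution $u_\infty$ of an elliptic equation with constant coefficients. The axis has codimension two, so $u_\infty$ extends smoothly. It is within $C\tau^2$ of its linear Taylor polynomial on $\{|z|<\tau,\ |s|<2\tau\}$, where $C$ does not depend on the sequence. Fix $\tau<1/4$ with $C\tau^2\le\frac12\tau^{2-\theta}$. It remains to show that $u_j\to u_\infty$ uniformly near the axis.

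Given $\gamma>0$, choose $R<1/4$ so that $|u_\infty-u_\infty(0,s_1)|\le\gamma$ on $\{|z|\le R,\ |s-s_1|\le R\}$ whenever $|s_1|\le1/2$. Let $\eta\le R$. On the tube $U=\{|z|<\eta,\ |s-s_1|<R\}$, put
\[
\xi_j=2\gamma+\frac2{R^2}\Big(|s-s_1|^2-C_1\Pi_j+C_1\sup_U|\Pi_j|\Big)+C_2\epsilon_j(1-|z|^{2-\theta}).
\]
The Hessian of $|z|^{2-\theta}$ is at least $c|z|^{-\theta}$. So for a suitable $C_2$, \eqref{equ:barrier} gives $L_j\xi_j\le-\epsilon_j|z|^{-\theta}$. For large $j$, we have $|u_j-u_\infty(0,s_1)|\le\xi_j$ on $\partial U$ off the axis. By Lemma~\ref{lem:max}, this inequality holds in $U^*$. On the slice $s=s_1$ we have $\xi_j\le2\gamma+C\eta R^{-2}+o(1)$. As $\gamma$ and then $\eta$ are arbitrary, the claim follows.
\end{proof}

\section{Analyticity: proof of Theorem~A}\label{sec:analytic}
Apply Proposition~\ref{prop:linear} to the bounded solution $\sigma$ of $L\sigma=0$. Interior estimates for the rescaled operators show that, for every $\theta\in(0,1)$ and on every smaller cylinder,
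\begin{equation}\label{equ:sigma}
|D_z^2\sigma|+v^{1/2}|D_zD_s\sigma|+v\,|D_s^2\sigma|\le C|z|^{-\theta},\qquad v=v(s,|z|).
\end{equation}
They also give the corresponding scaled bounds for higher derivatives.

A bound $|D^2u|\le C|z|^{-\theta}$ implies $u\in C^{1,1-\theta}$. To see this, join two points at distance $\rho$ by moving each radially into $\{|z|\ge\rho\}$, and then connecting them there by a path of length $O(\rho)$. In particular, the functions $q$ and $h$ in~\eqref{equ:slice} are H\"older continuous with any exponent less than one.

Shrink $Z$ so that $\rho_0<1/4$ and all our estimates hold near its closure, which we write as $\bar Z=\bD\times\bB$. Put $\Lambda=\log(1/|z|)$.

\subsection*{The equation on a slice}
For $\mu>0$, let $K_\mu(z)$ be the first term on the right side of~\eqref{equ:expansion}. The two determinations of $\log\zeta$ along $\{a=0,\ \beta>0\}$ differ by $2\pi i$, and $\operatorname{Re}(2\pi i\zeta^2)=-4\pi\mu a\beta$. So $K_\mu-\kappa\Theta$ is $C^1$, and it is smooth away from $0$. Moreover,
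\[
(\partial_\beta^2+\mu^2\partial_a^2)K_\mu=0,\qquad
\partial_a^2K_\mu=-\frac\kappa{4\pi\mu}\big(\log(a^2+\mu^2\beta^2)+3\big).
\]

Consider arbitrary data $q,h\in C^{1/6}(\bD)$ and $k\in C^{2,1/8}(\partial\bD)$, with $q>0$. Put $\mu=\sqrt{q(0)}$. Let $w\in C^{2,1/8}(\bD)$ be the solution of
\begin{equation}\label{equ:w}
w_{\beta\beta}+qw_{aa}=h-(q-\mu^2)\,\partial_a^2K_\mu\ \text{ in }\bD,
\qquad w=k+\kappa\Theta-K_\mu\ \text{ on }\partial\bD .
\end{equation}
The right side of the equation belongs to $C^{1/8}$, because $q-\mu^2$ vanishes at $0$. Define
\[
\cS(q,h,k)=\partial_a^2K_\mu+w_{aa}.
\]
We regard this as an element of the Banach space $\cE=\R\times C^1(S^1)\times C^{1/8}(\bD)$, where $(c,f_1,f_2)$ stands for the function $c\Lambda+f_1(z/|z|)+f_2(z)$. Inversion of bounded operators is analytic. So Schauder theory shows that $w$ and $\cS$ depend real analytically on $(q,h,k)$.

\begin{lem}\label{lem:slice}
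Fix $s\in\bB$. Let $q,h$ be as in~\eqref{equ:slice}, and let $k=(K-\kappa\Theta)(\cdot,s)|_{\partial\bD}$. Then
\[
K(\cdot,s)=K_\mu+w\qquad\text{and}\qquad K_{aa}(\cdot,s)=\cS(q,h,k).
\]
Consequently $\kappa>0$, the function $V$ is comparable to $\Lambda$, and $v(s,\rho)$ is comparable to $\log(1/\rho)$.
\end{lem}
\begin{proof}
The difference $K-K_\mu-w$ is $C^1$ on $\bD$ and vanishes on $\partial\bD$. Away from $0$, it is annihilated by $\partial_\beta^2+q\partial_a^2$. If it were not zero, it would have a strict extremum at $0$. Hopf's lemma, applied to a small disc with $0$ on its boundary, would then give it a nonzero gradient at $0$. This is impossible.

Hence $K_{aa}=\kappa\Lambda/(2\pi\mu)+O(1)$, uniformly in $s$. The remaining assertions follow, since $K_{aa}$ is comparable to $V\ge C^{-1}$.
\end{proof}

The coefficient $K_{aa}$ of $L$ is now determined by the first derivatives of $\sigma$ and by data away from the axis. We can therefore treat $L\sigma=0$ as a quasilinear equation for $\sigma$.

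\subsection*{Function spaces}
For $x=(z,s)\in\bar Z^*$, consider the box
\[
\{(z',s')\in\bar Z:\ |z'-z|\le|z|/2,\ \ |s'-s|\le|z|\Lambda(z)^{1/2}\}.
\]
Let $\|f\|_x$ be the $C^{1/10}$ norm of $f$ on this box, after rescaling both radii to one. Define Banach spaces
\begin{gather*}
\mathcal M=\Big\{f:\sup_x\|f\|_x<\infty\Big\},\qquad
Y=\Big\{f:\sup_x|z|^{1/2}\|f\|_x<\infty\Big\},\\
X=\big\{u\in C^1(\bar Z)\cap C^2(\bar Z^*):\ D_z^2u,\ \Lambda^{1/2}D_zD_su,\ \Lambda D_s^2u\in Y\big\}.
\end{gather*}
We use the same letters for vector-valued functions. Then $\mathcal M$ is a Banach algebra, $\mathcal MY\subset Y$, and $\Lambda\mathcal M\subset Y$. We have $X\subset C^{1,1/2}(\bar Z)$, so the inclusion $X\subset C^{1,1/3}(\bar Z)$ is compact. There are also bounded maps
\begin{equation}\label{equ:inclusions}
C^{1/3}(\bar Z)\to\mathcal M,\qquad
C^{1/3}(\bar Z)\to C^{1/6}\big(\bB;C^{1/6}(\bD)\big),\qquad
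C^{1/6}(\bB;\cE)\to\Lambda\mathcal M .
\end{equation}
In~\eqref{equ:L}, the function $K_{aa}$ enters only the coefficients of $D_s^2$, and it enters them affinely. It follows from Lemma~\ref{lem:slice} and~\eqref{equ:inclusions} that $L\colon X\to Y$ is bounded.

\begin{lem}\label{lem:inverse}
For $\chi_1\in C_c^\infty(Z)$, there is a bounded operator $\cG\colon Y\to X$ such that $\cG Lu=\chi_1u$ for all $u\in X$ with compact support in $Z$.
\end{lem}
\begin{proof}
Given $f\in Y$, solve $Lu=f$ on $Z\cap\{|z|>\epsilon\}$ with zero boundary values. The function $C\|f\|_Y(1-|z|^{3/2})$ is a barrier, independent of $\epsilon$. Letting $\epsilon\to0$, we obtain a solution $u$ on $Z^*$ with $|u|\le C\|f\|_Y$, which vanishes on $\partial Z$ off the axis. By Lemma~\ref{lem:max}, applied in a larger cylinder, it is the only bounded solution with these boundary values. In particular, it is linear in $f$.

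Put $\cG f=\chi_1u$. Proposition~\ref{prop:linear} with $\theta=1/2$, together with the interior Schauder estimates for the rescaled operators, gives $\|\cG f\|_X\le C\|f\|_Y$. Here we use that $v(s,|z|)$ is comparable to $\Lambda$. Uniqueness gives the identity $\cG Lu=\chi_1u$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Choose a smooth function $\chi(s)$ with compact support in the interior of $\bB$, equal to $1$ near $0$. For small $\lambda\in\R^{d-2}$, put
\[
\Phi_\lambda(s)=s+\chi(s)\lambda,\qquad \sigma^\lambda(z,s)=\sigma(z,\Phi_\lambda(s)).
\]
We show that $\lambda\mapsto\sigma^\lambda\in X$ is real analytic near $0$.

\smallskip
\textbf{Step 1}: this map is continuous.

Use~\eqref{equ:sigma} and its higher order versions with $\theta=1/4$. They show that the boxes centered in $\{|z|<\eta\}$ contribute $O(\eta^{1/4})$ to the second order part of $\|\sigma^\lambda\|_X$, uniformly in $\lambda$. Away from the axis $\sigma$ is smooth, and $D\sigma$ is uniformly continuous on $\bar Z$.

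\smallskip
\textbf{Step 2}: an analytic equation for $\sigma^\lambda$.

Define the operator $D_s^\lambda$ by $D_s^\lambda(f\circ\Phi_\lambda)=(D_sf)\circ\Phi_\lambda$. Its coefficients are smooth in $s$ and rational in $\lambda$. Put $k^\lambda(s)=(K-\kappa\Theta)(\cdot,\Phi_\lambda(s))|_{\partial\bD}$. This is analytic in $\lambda$, with values in $C^{1/6}(\bB;C^{2,1/8}(\partial\bD))$, because $K$ is analytic in the charts off the axis. For an $\R^{d-2}$-valued function $u\in X$ close to $\sigma$, set
\[
H[u]=D^\lambda_su,\qquad q[u]=\det H[u],\qquad h[u]=u_a\cdot\adj(H[u])u_a,
\]
\[
W[u]=\begin{pmatrix}\cS(q[u],h[u],k^\lambda)&u_a^{\,t}\\u_a&H[u]\end{pmatrix},
\qquad
\cN(\lambda,u)=\adj(W[u]):(\partial_a,D^\lambda_s)^2u+u_{\beta\beta}.
\]
Here $\cS$ is applied on each slice. By Lemma~\ref{lem:slice} and $L\sigma=0$, we have $\cN(\lambda,\sigma^\lambda)=0$.

Composition with an analytic map between Banach spaces is an analytic operation on H\"older functions on the compact set $\bB$. So by~\eqref{equ:inclusions}, the entries of $\adj(W[u])$ are analytic functions of $(\lambda,u)\in\R^{d-2}\times C^{1,1/3}(\bar Z)$. Those multiplying two $s$-derivatives take values in $\Lambda\mathcal M$, and the others take values in $\mathcal M$. Hence $\cN$ is an analytic map into $Y$ near $(0,\sigma)\in\R^{d-2}\times X$, and
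\[
D_u\cN(0,\sigma)=L+\cT .
\]
The operator $\cT\colon X\to Y$ comes from varying the coefficients. It factors through $C^{1,1/3}(\bar Z)$, so it is compact.

\smallskip
\textbf{Step 3}: the implicit function theorem.

Choose a smooth function $\vartheta(z)$ with compact support in the interior of $\bD$, equal to $1$ near $0$. The function $(1-\vartheta)(\sigma^\lambda-\sigma)\in X$ is supported away from the axis, so it is analytic in $\lambda$. It remains to treat $u^\lambda:=\vartheta(\sigma^\lambda-\sigma)$. These functions are supported in a fixed compact subset of $Z$. Take $\chi_1=1$ on that set in Lemma~\ref{lem:inverse}, and put
\[
\cF(\lambda,u)=u-\cG Lu+\cG\,\cN\big(\lambda,\ \sigma+u+(1-\vartheta)(\sigma^\lambda-\sigma)\big).
\]
Then $\cF$ is analytic, $\cF(\lambda,u^\lambda)=0$, and $D_u\cF(0,0)=I+\cG\cT$ is a Fredholm operator on $X$.

Choose points $x_1,\dots,x_n\in Z^*$ such that evaluation at them is injective on the kernel of this operator. The values $u^\lambda(x_i)$ are already known to be analytic in $\lambda$. The augmented analytic map
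\[
(\lambda,u)\mapsto\Big(\cF(\lambda,u),\ \big(u(x_i)-u^\lambda(x_i)\big)_i\Big)
\]
vanishes at $(\lambda,u^\lambda)$. Its $u$-derivative at the origin is injective and Fredholm, so it has a bounded left inverse. Compose with this left inverse and apply the analytic implicit function theorem. By Step~1, $u^\lambda$ is the unique small solution, so it is analytic in $\lambda$.

\smallskip
\textbf{Step 4}: conclusion.

Restrict $q[\sigma^\lambda]$ and $h[\sigma^\lambda]$ to the slice $s=0$. We find that $q(\cdot,\lambda)$ and $h(\cdot,\lambda)$ are analytic in $\lambda$, with values in $C^{1/6}(\bD)$. Therefore $\mu$, and the solution $w$ of~\eqref{equ:w}, depend analytically on the slice. With Lemma~\ref{lem:slice}, this proves~\eqref{equ:expansion} and $\kappa>0$.

The function $K_\mu$ and its gradient vanish at $0$. So $\Sigma$ is the analytic graph $\{a=0,\ b=-w_\beta(0,s)\}$. On it, $D\phi=(w_a,0,D_sw)(0,s)$ is analytic. This map is an immersion, since $D_s^2w(0,s)=H(0,s)>0$, and it is injective by strict convexity.
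\end{proof}

\section{Polytopes: proof of Theorem~B}\label{sec:polytopes}
The jump condition in~$(\star)$ is homogeneous. So in Theorem~A, the determinant may equal any positive constant.

Let $T=D\phi\colon P\to Q$ be as in~(F3). An outer normal of $Q$ is a vector in the space containing $P$.
\begin{lem}\label{lem:oblique}
If $T(x)$ lies on a facet of $Q$ with outer normal $\nu$, then $x+t\nu\notin P$ for all $t>0$.
\end{lem}
\begin{proof}
Otherwise strict convexity gives $\langle T(x+t\nu),\nu\rangle>\langle T(x),\nu\rangle=\max_Q\langle\cdot,\nu\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~B(i)]
Let $x\in F\cap T^{-1}(G)$. Translating $P$ and $Q$, we may assume that $x=0$ and $T(x)=0$. Let $\nu_1,\nu_2$ be outer normals of the two facets of $Q$ containing $G$. By Lemma~\ref{lem:oblique}, both point strictly out of $P$ at $x$. After rescaling them, we can choose linear coordinates such that $P=\{a\ge0\}$ near $0$, with $\nu_1=-\partial_a$ and $\nu_2=-\partial_a+\partial_b$. Then $Q=\{\alpha\ge\max(\beta,0)\}$ near $0$.

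Since $T$ maps $\partial P$ onto $\partial Q$, we have $\phi_a=\max(\phi_b,0)$ on $F$ near $0$. So $\phi(|a|,b,s)$ satisfies the hypotheses of Theorem~A with $\kappa=2$, and locally $\Sigma=F\cap T^{-1}(G)$.
\end{proof}

We recall the setting of~\cite{AH23}. Let $\Delta$ be a reflexive polytope of dimension $d+1$, with boundary $A$. Let $B$ be the boundary of a polytope in the dual space, cut out by inequalities $\langle m,x\rangle\le h(m)$, where $m$ runs over the nonzero lattice points of $\Delta$ and $h(m)>0$. A solution is a convex function $\Psi$ on the dual space, at bounded distance from the support function of $\Delta$, whose Monge--Amp\`ere measure on the open facets of $B$ is a constant multiple of the lattice measure. Its c-gradient at $x\in B$ consists of the $p\in A$ such that $\Psi(x')\ge\Psi(x)+\langle p,x'-x\rangle$ for all $x'\in B$.

\begin{proof}[Proof of Theorem~B(ii)]
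Let $m_1,m_2$ be the primitive outer normals of the facets of $B$ through $x$. Let $n_1,n_2$ be those of the facets of $A$ through $T(x)$. By hypothesis, $\langle m_i,n_j\rangle=1$ for all $i,j$. Near $T(x)$, the set $A$ is given by
\begin{equation}\label{equ:A}
\max(\langle p,n_1\rangle,\langle p,n_2\rangle)=1 .
\end{equation}

On the hyperplane $\{\langle m_1,y\rangle=h(m_1)\}$, put $a=\langle m_2,y\rangle-h(m_2)$. Choose the remaining affine coordinates so that $\partial_b=n_2-n_1$. The map $y\mapsto y-a^+n_1$ parametrizes $B$ near $x$. It preserves lattice volume on both halves, because $\langle m_i,n_1\rangle=1$. Let $\phi$ be the pullback of $\Psi-m_1$.

On the $i$th facet, $T$ modulo $\R m_i$ is a continuous selection of subgradients of $\Psi$. By~\eqref{equ:A}, it is injective near $x$. So $\phi$ is $C^1$ and strictly convex on each closed half, with the same constant determinant on both. On the wall, let $p$ be the value of $T$. Then $\phi_b=\langle p,n_2-n_1\rangle$, and by~\eqref{equ:A},
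\[
\phi_a(0+,\cdot)-\phi_a(0-,\cdot)=1-\langle p,n_1\rangle=\max(\phi_b,0).
\]
Thus Theorem~A applies. Finally, $\phi_b=0$ exactly when $p$ lies in the ridge, so $\Sigma$ is the singular set.
\end{proof}

\section{A curved singular set: proof of Theorem~C}\label{sec:curved}
Let $P$, $Q$ and $T=D\phi$ be as in the introduction. The polytope $Q$ is defined by the inequalities $p_j-p_i\le l_j$ for $i\ne j$. Each of its points has a unique representative with $\max_j(p_j-l_j)=0$, and this representative lies in the box $\prod[0,l_i]$. Let $p(x)$ be the representative of $T(x)$. In these terms, the facets of $Q$ are the sets $\{p_i=0,\ p_j=l_j\}$, with outer normals $e_j-e_i$. The next lemma also holds when $d=2$.

\begin{lem}\label{lem:match}
For $x\in P$, we have $x_i=0$ if and only if $p_i(x)=0$.
\end{lem}
\begin{proof}
If $p_i(x)=0$, then $T(x)$ lies on a facet with outer normal $e_j-e_i$. So $x_i=0$ by Lemma~\ref{lem:oblique}. Conversely, let $x$ lie in the open facet $\{x_i=0\}$. Then $T(x)\in\partial Q$, so $p_k(x)=0$ for some $k$. By the first part, $k=i$. Continuity extends this to the closed facet.
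\end{proof}

Define $\Sigma\cap P$ to be the set where $p_i=0$ for at least one $i$, and $p_j=l_j$ for at least two $j$. Extend it to $B$ by sign changes. The set $\Sigma\cap P$ is the preimage under the homeomorphism $T$ of a union of closed ridges of $Q$. So $\Sigma$ is a finite cell complex, and it is the closure of its open $(d-2)$-cells. By Lemma~\ref{lem:match}, each such cell in $P$ lies in an open facet of $P$. By Theorem~B(i), it is real analytic, and $D^2\phi$ is unbounded near each of its points, since $\phi_{aa}\ge K_{aa}$ in the coordinates used there.

Now let $x\in\partial P\setminus\Sigma$. There is a unique $j$ with $p_j(x)=l_j$, and $x_j>0$ by Lemma~\ref{lem:match}. Use $(x_k)_{k\ne j}$ as a chart on $B$ near $x$. In this chart, the gradient of $\phi-l_jx_j$ is $(\operatorname{sgn}(x_k)\,p_k)_{k\ne j}$. By Lemma~\ref{lem:match}, it is continuous and takes the coordinate hyperplanes into a null set. So $\phi-l_jx_j$ is a strictly convex Alexandrov solution, and it is analytic by~(F1). Together with the open facets, these charts form a special affine atlas on $B\setminus\Sigma$. This proves the first part of Theorem~C.

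\begin{rmk}\label{rmk:NA}
Let $\psi(p)=\max_{x\in B}(\langle x,p\rangle-\phi(x))$, and let $\Psi$ be the Legendre transform of the restriction of $\psi$ to $\prod[-l_i,l_i]$. Since $\phi$ is even and $p(x)$ has nonnegative entries, $\Psi|_B=\phi$. For integers $l_i$, the function $\Psi$ defines a semipositive toric metric on $\mathcal L=\mathcal O(2l_0,\dots,2l_d)$.

Let $\mathcal X\subset(\mathbb P^1)^{d+1}$ be the hypersurface over $\mathbb C(\!(t)\!)$ given by $1+tf=0$, where $f$ is a general Laurent polynomial with Newton polytope $[-1,1]^{d+1}$. As in~\cite{HJMM24}, the comparison theorem of~\cite{Vil21} shows that on the open facets of $B$, the non-Archimedean Monge--Amp\`ere measure of this metric is $d!$ times the real one. The mass there is
\[
d!\,2^{d+1}\vol(Q)=d!\,2^{d+1}\sum_j\prod_{i\ne j}l_i=(\mathcal L^d\cdot\mathcal X),
\]
which is the total mass. So $\Psi$ gives the non-Archimedean Calabi--Yau metric; see~\cite{Li23} for its relation to the Ricci-flat metrics. This interpretation is not used in the proofs.
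\end{rmk}

For the second part of Theorem~C, we study the cell
\[
\Sigma_0=\{x\in P:\ p_0=0,\ p_1=l_1,\ p_2=l_2,\ 0<p_k<l_k\text{ for }k\ge3\}
\]
as $l_0\to\infty$. Let $P'$, $Q'$ and $\phi'$ be the objects of dimension $d-1$ attached to $(l_1,\dots,l_d)$. Identify $P'$ with the facet $\{x_0=0\}$ of $P$, and put $\psi'(p')=\max_{y\in P'}(\langle y,p'\rangle-\phi'(y))$.

Strongly anisotropic transport maps converge in the interior to Knothe maps~\cite{CGS10}. We need such a statement on the boundary.

\begin{lem}\label{lem:knothe}
As $l_0\to\infty$, the function $\phi|_{P'}$ converges uniformly to $\phi'$, up to additive constants.
\end{lem}
\begin{proof}
The constants below do not depend on $l_0$. Write $x=(t,(1-t)y)$ with $y\in P'$. For the uniform measure on $P$, the variables $t$ and $y$ are independent, $y$ is uniform, and $t$ has density $d(1-t)^{d-1}$. Write $p=(p_0,p')$, and use $p'\in Q'$ and $u=p_0-\psi'(p')$ as coordinates on $Q$. They are uniformly distributed on a region whose fibers over $Q'$ are intervals with endpoints $O(1)$ and $l_0+O(1)$.

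Put $\cD(y,p')=\phi'(y)+\psi'(p')-\langle y,p'\rangle\ge0$. Then
\[
\langle x,p\rangle=(1-t)\phi'(y)+\psi'(p')+tu-(1-t)\cD(y,p').
\]
So the optimal plan maximizes the mean of $tu-(1-t)\cD$. We compare it with the following plan. Couple $t$ and $u$ monotonically, which maximizes the mean of $tu$. If $C\le u\le l_0-C$, then $p'$ is conditionally uniform on $Q'$, and we take $y=D\psi'(p')$, so that $\cD=0$. On the remaining mass, which is $O(1/l_0)$, we take $y$ uniform and independent. The comparison shows that for the optimal plan, the mean of $(1-t)\cD$ is at most $C/l_0$.

Hence there is $t_*\le l_0^{-3/4}$ such that the mean of $\cD$ on the slice $t=t_*$ is at most $Cl_0^{-1/4}$. On $P'\times Q'$, the continuous function $\cD$ vanishes only on the graph of $D\phi'$. So $p'\to D\phi'$ in measure on this slice. The function $f(t,y)=\phi(t,(1-t)y)$ satisfies
\[
D_yf=(1-t)p',\qquad \partial_tf=u+O(1).
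\]
It follows that $f(t_*,\cdot)\to\phi'$ uniformly, up to constants.

It remains to compare $f(t_*,\cdot)$ with $f(0,\cdot)$. Put $\tau=l_0^{-1/2}$. Monotonicity of $T$ gives $(\tilde t-t)(\tilde u-u)\ge-C$ for any two points of its graph. If $t\le\tau$, then every point with $\tilde t\ge2\tau$ has $\tilde u\ge u-C/\tau$. So the set $\{\tilde u<u-C/\tau\}$ has mass at most $2d\tau$. This forces $u\le C/\tau+Cl_0\tau\le Cl_0^{1/2}$. Since also $u\ge-C$, we get $|f(t_*,y)-f(0,y)|\le Cl_0^{-1/4}$.
\end{proof}

Let $S\subset Q'$ be the set where $p_1=l_1$, $p_2=l_2$, and $0<p_k<l_k$ for $k\ge3$. It is an open piece of a hyperplane, contained in the interior of $Q'$.

\begin{lem}\label{lem:reflection}
If $l_1\ne l_2$, then $D\psi'(S)$ is not contained in a hyperplane of $P'$.
\end{lem}
\begin{proof}
Suppose that it is, and assume $l_1<l_2$. Put $f=\phi'-l_1y_1-l_2y_2$ and $e=e_1-e_2$. The gradient image of $f$ is $Q''=Q'-l_1e_1-l_2e_2$. We have $\partial_ef=0$ on $D\psi'(S)$, and $\partial_e^2f>0$. So the hyperplane is transverse to $e$. Let $R$ be the affine reflection that fixes the hyperplane and reverses $e$. Let $R^*$ be the transpose of its linear part. It fixes $\{p_1=p_2\}$ pointwise and changes the sign of $p_1-p_2$.

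The functions $f$ and $f\circ R$ are analytic solutions of the same elliptic equation, with the same Cauchy data on $D\psi'(S)$. So they agree near this set. By analytic continuation on convex sets,
\begin{equation}\label{equ:reflect}
\begin{aligned}
Df\circ R&=R^*\circ Df&&\text{on the interior of }P'\cap RP',\\
(Df)^{-1}&=R\circ(Df)^{-1}\circ R^*&&\text{on the interior of }Q''\cap R^*Q''.
\end{aligned}
\end{equation}

Consider $y_*=(Df)^{-1}(0)$. It lies in the closure of $D\psi'(S)$, so $R$ fixes it. By Lemma~\ref{lem:match}, its coordinates $y_1,y_2$ are positive. As $R$ preserves the coordinates $y_k$ with $k\ge3$, the polytope $P'$ is $R$-invariant near $y_*$. By~\eqref{equ:reflect}, $R^*$ preserves the tangent cone of $Q''$ at $0$. This cone is
\[
\{\max(p_1,p_2)\le p_k\text{ for all }k\ge3\}.
\]
Its only extreme rays outside $\{p_1=p_2\}$ are spanned by $-e_1$ and $-e_2$. Hence $R^*$ exchanges $e_1$ and $e_2$, and it fixes the other $e_k$.

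Now consider the vertex $w$ of $Q''$ corresponding to $(0,l_2,l_3,\dots,l_d)\in Q'$. Its image $R^*w$ corresponds to $(l_1,l_2-l_1,l_3,\dots,l_d)$, which is an interior point. By~\eqref{equ:reflect}, $(Df)^{-1}$ extends to a diffeomorphism near $w$. By Lemma~\ref{lem:match}, it maps a neighborhood of $w$ in $Q''$ onto a neighborhood in $P'$ of a point of the open facet $\{y_1=0\}$. Its derivative therefore takes a pointed cone onto a half-space. Since $d-1\ge2$, this is impossible.
\end{proof}

\begin{proof}[End of the proof of Theorem~C]
The cell $\Sigma_0$ is connected and real analytic. If a nonempty open subset of it lies in a hyperplane of $P'$, then all of it does. Suppose that this happens for a sequence $l_0\to\infty$. After passing to a subsequence, the hyperplanes converge.

For each $p'\in S$, the point $T^{-1}(0,p')\in\Sigma_0$ maximizes $\langle y,p'\rangle-\phi(0,y)$ over $y\in P'$. By Lemma~\ref{lem:knothe} and the strict convexity of $\phi'$, it converges to $D\psi'(p')$. So $D\psi'(S)$ lies in the limiting hyperplane, which contradicts Lemma~\ref{lem:reflection}.
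\end{proof}

\end{document}
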